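# Every closed set is the singular set of a minimizing free boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed set $K\subset\mathbb R^{d-7}$ we construct an entire minimizer of the Alt–Caffarelli functional in $\mathbb R^d$, with a smooth weight arbitrarily close to $1$, whose free boundary is singular exactly on $\{0\}\times K$. The blow-up at each singular point is the cylinder over the De Silva–Jerison cone. Conversely, for any minimizer, we prove that this blow-up is unique wherever it occurs, and that the points where it occurs form locally a closed subset of a $C^{1,\alpha}$ manifold of dimension $d-7$.

## 1. Introduction

For a smooth positive weight $Q$, the Alt–Caffarelli functional [AC] is
$$J_Q(u;D)=\int_D|\nabla u|^2+Q^2\,\mathbf 1_{\{u>0\}} .$$
A *minimizer* is a function $u\ge0$ that minimizes $J_Q$ against compactly supported perturbations. It is *entire* if its domain is $\mathbb R^d$. We write $F(u)=\partial\{u>0\}$, and $\operatorname{Sing}(u)$ for the set where $F(u)$ is not a smooth hypersurface. The *blow-ups* at $z\in F(u)$ are the subsequential limits, as $\rho\to0$, of
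$$u_{z,\rho}=\frac{u(z+\rho\,\cdot)}{\rho\,Q(z)} .$$

### Previous results

* **Size.** De Silva and Jerison [DJ] found a singular minimizing cone in $\mathbb R^7$. There is none in dimensions at most $4$ [CJK, JS] or, by the recent preprint [O], in dimensions $5$ and $6$. Hence $\dim\operatorname{Sing}(u)\le d-7$ by Weiss [W], and $\operatorname{Sing}(u)$ is $(d-7)$-rectifiable by Edelen–Engelstein [EE].
* **Blow-ups.** Uniqueness at a singular point is known when one blow-up has an *isolated* singularity [ESV1, ERZ, CV].
* **Examples.** Further minimizing cones appear in [FTW]. Jeong [J], adapting Caffarelli–Hardt–Simon, constructed non-conical classical solutions with one singular point.

See [F] for a survey. To my knowledge, no minimizer was known whose singular set is not a manifold, and uniqueness was not known for any blow-up with a non-isolated singularity.

### New results

Let $d=7+\ell$ with $\ell\ge1$. Let $U$ be the De Silva–Jerison cone, extended to $\mathbb R^7\times\mathbb R^\ell$ as a function of the first factor.

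**Theorem A.** *Let $K\subset\mathbb R^\ell$ be any closed set, and let $m\in\mathbb N$ and $\eta>0$. There are $Q\in C^\infty(\mathbb R^d)$ with $\|Q-1\|_{C^m(\mathbb R^d)}\le\eta$ and an entire minimizer $u$ of $J_Q$ such that*
$$\operatorname{Sing}(u)=\{0\}\times K .$$
*Moreover, $Q-1$ vanishes to infinite order on $\{0\}\times\mathbb R^\ell$, and $u-U$ vanishes to infinite order at each singular point.*

Thus singular sets of minimizers can have any Hausdorff dimension in $[0,d-7]$. They can be Cantor sets of positive $\mathcal H^{d-7}$ measure, and isolated singularities can accumulate. This happens already in $\mathbb R^8$.

Let $\operatorname{Sing}_U(v)$ be the set of points at which some blow-up of $v$ is a rotation of $U$.

**Theorem B.** *There is $\alpha=\alpha(d)>0$ with the following property. Let $v$ minimize $J_Q$ for a smooth $Q>0$, for instance $Q\equiv1$, and let $z_0\in\operatorname{Sing}_U(v)$. Then in a neighbourhood of $z_0$:*

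1. *at each $z\in\operatorname{Sing}_U(v)$ the blow-up $U_z$ is unique, and $\|v_{z,\rho}-U_z\|_{L^2(B_1)}\le C\rho^\alpha$ for small $\rho$;*
2. *$\operatorname{Sing}_U(v)$ is a closed subset of an $\ell$-dimensional $C^{1,\alpha}$ submanifold.*

Together, the theorems determine the local structure of this stratum. Up to $C^{1,\alpha}$ changes of coordinates, the sets $\operatorname{Sing}_U(v)$ are exactly the closed subsets of $\mathbb R^{d-7}$. I do not settle which closed sets occur when $Q\equiv1$.

### Method and credit

The model for Theorem A is Simon's construction [S2] of stable minimal hypersurfaces with prescribed singular set, which Liu [L] showed to be minimizing. From Simon I take the idea of opening a very thin neck over the complement of $K$.

Simon absorbs the errors into the metric. Here the Laplacian is fixed, so $u$ must be exactly harmonic and cannot be modified locally. We instead solve the problem to infinite order, and remove the remaining error with sources placed inside the zero phase (Lemma 4.2). Minimality then follows from a stability estimate (Proposition 3.2), which also drives Theorem B.

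The use of barriers with a rate between the two indicial roots follows Hardt–Simon [HS], Székelyhidi [Sz] and Edelen–Székelyhidi [ES]. The growth–decay argument in Section 6 follows Simon [S1].

## 2. Preliminaries

Write $z=(x,y)\in\mathbb R^n\times\mathbb R^\ell$, $d=n+\ell$ and $r=|x|$. The theorems use $n=7$. The *axis* is $\{r=0\}$. Functions of $x$ are also regarded as functions on $\mathbb R^d$, which preserves minimality.

We write $f=O^*(m)$ if $|D^kf|\le C_k\,m\,r^{-k}$ for all $k\ge0$. We write $u\prec v$ if $u<v$ on $\overline{\{u>0\}}$.

### 2.1 Minimizers

A *defining function* for $u$ is a smooth $\tilde u$ with $u=\tilde u^+$ and $\nabla\tilde u\ne0$ on $\{\tilde u=0\}$. We call $u$ a *classical solution with weight $Q$* if, in addition, $\Delta\tilde u=0$ on $\{\tilde u>0\}$ and $|\nabla\tilde u|=Q$ on $\{\tilde u=0\}$.

A smooth $\Phi$ is a *strict supersolution* if $\Delta\Phi<0$ on $\{\Phi\ge0\}$ and $0<|\nabla\Phi|<Q$ on $\{\Phi=0\}$. It is a *strict subsolution* if $\Delta\Phi>0$ and $|\nabla\Phi|>Q$ on these respective sets.

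We use the following facts; see [AC, KN, V].

**(M1)** Minimizers are subharmonic, and harmonic where positive. Locally bounded families are locally equi-Lipschitz. They are nondegenerate: $\sup_{B_\rho(z)}v\ge c\rho$ for $z\in\overline{\{v>0\}}$. Minimizers in a ball with Lipschitz boundary data exist and are continuous up to the boundary.

**(M2)** If $Q_k\to Q$ locally uniformly, a locally bounded sequence of minimizers of $J_{Q_k}$ subconverges, locally uniformly and in energy, to a minimizer of $J_Q$. Where the limit is classical and $Q_k\to Q$ smoothly, the minimizers are eventually classical and converge smoothly up to their free boundaries.

**(M3)** [ESV2] An entire minimizer of $J_1$ has connected positivity set. If $u\le v$ are two such minimizers, then $u\equiv v$ or $u\prec v$.

**(M4)** A minimizer $v$ cannot be touched from above by $\Phi^+$ at a point of $\overline{\{v>0\}}$ if $\Phi$ is a strict supersolution. It cannot be touched from below by $\Phi^+$ at a point of $\{\Phi\ge0\}$ if $\Phi$ is a strict subsolution.

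The first part of (M4) also holds at a point $z_0$ of the fixed boundary near which the boundary datum vanishes. Indeed, put $\Psi=\Phi+a|z-z_0|^2-a'$ with $0<a'\ll a\ll1$. In a small ball around $z_0$, the function $h=(v-\Psi^+)^+$ is nonzero and compactly supported, and $v-h$ is a competitor. Since $|\nabla\Psi|\le Q$ there,
$$J_Q(v)-J_Q(v-h)\ge2\int\nabla\Psi\cdot\nabla h=-2\int h\,\Delta\Psi>0,$$
a contradiction.

### 2.2 Linearization

Let $u$ be a classical solution with weight $1$. On $F(u)$ put $\nu=\nabla u$, $H=-u_{\nu\nu}$ and $\mathcal B_uw=\partial_\nu w+Hw$. A *Jacobi field* is a smooth function on $\overline{\{u>0\}}$ with $\Delta w=0$ and $\mathcal B_uw=0$.

**Lemma 2.1.** *Let $u$ be as above, in an open set $D$. Let $u_k$ be classical solutions with weights $P_k$, let $v_k$ minimize $J_{Q_k}$, and let $0<M_k\to0$. Suppose that*
$$\tilde u_k\to\tilde u,\qquad Q_k\to1,\qquad (P_k-Q_k)/M_k\to0\qquad\text{in }C^\infty_{\rm loc}(D),$$
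*and that $(v_k-u_k)/M_k$ is locally bounded. Then on each $D'\Subset D$, for large $k$, there are defining functions $\tilde v_k$ such that $(\tilde v_k-\tilde u_k)/M_k$ is bounded in every $C^m$. Every subsequential limit restricts to a Jacobi field of $u$.*

*Proof.* By (M2), $v_k\to u$ smoothly. Away from $F(u)$, either both functions are harmonic, or both vanish and we take $\tilde v_k=\tilde u_k$.

Near a point of $F(u)$ with $\nu=e_d$, write the level sets $\{u_k=s\}$ and $\{v_k=s\}$ as graphs $z_d=p_k(z',s)$ and $z_d=q_k(z',s)$. Here $s\ge0$, and $s=0$ gives the free boundaries. Both functions solve the same quasilinear elliptic equation. On $s=0$ they satisfy the oblique condition
$$1+|\nabla'p|^2=P(z',p)^2p_s^2,$$
with $P=P_k$ and $P=Q_k$ respectively.

The quotient $(q_k-p_k)/M_k$ is bounded and solves a linear oblique problem with uniformly smooth coefficients and data. By Schauder estimates it is bounded in every $C^m$. Extend it across $s=0$ with the same bounds, undo the change of variables, and patch with a partition of unity. This gives $\tilde v_k$.

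A limit $w$ is harmonic in $\{u>0\}$. Given $z\in F(u_k)$, there is a point $z-M_k(w+o(1))\nu$ on $F(v_k)$. Subtracting the free boundary conditions at these two points gives $M_k(\partial_\nu w-u_{\nu\nu}w)=o(M_k)$. ∎

Note that $|v_k-u_k|\le|\tilde v_k-\tilde u_k|$, and that $v_k-u_k$ eventually vanishes on compact sets disjoint from $\overline{\{u>0\}}$.

### 2.3 The cone and its foliation

Let $U$ be a one-homogeneous minimizer of $J_1$ in $\mathbb R^n$ with $\operatorname{Sing}(U)=\{0\}$. Put
$$\Omega=\{U>0\},\qquad\Sigma=\Omega\cap\mathbb S^{n-1},\qquad\beta=\tfrac{n-2}2 .$$
Since $F(U)\setminus\{0\}$ is analytic, $U$ has a one-homogeneous defining function $\tilde U$ on $\mathbb R^n\setminus\{0\}$ that is harmonic on $\{\tilde U>-c_0r\}$ for some $c_0>0$.

Let $\lambda_1<\lambda_2\le\cdots$ and $\phi_i$ be the eigenvalues and orthonormal eigenfunctions of $-\Delta_\Sigma$ with the boundary condition $\mathcal B_U\phi=0$. We have $\lambda_1<0$ and $\phi_1>0$ on $\overline\Sigma$. Extend $\phi_1$ to a smooth positive function on the sphere.

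Assume $\lambda_1>-\beta^2$. Then $r^a\phi_i$ is a Jacobi field for two *roots*, $a=a_i>-\beta$ and $a=2-n-a_i$. For $i=1$ we write them as $-\gamma$ and $-\gamma'$, so that
$$0<\gamma<\beta<\gamma'.$$

De Silva, Jerison and Shahgholian [DJS, Theorem 1.1] constructed entire minimizers $U_{-1}\le U\le U_1$ with analytic free boundaries at distance $1$ from the origin. Put $U_0=U$, $U_{\pm t}=tU_{\pm1}(\cdot/t)$ for $t>0$, and $\Omega_t=\{U_t>0\}$. The graphs of these *leaves* foliate $\mathbb R^n\times[0,\infty)$, with $U_s\prec U_t$ for $s<t$. Moreover, on the common positivity set,
$$U_{\pm1}-U=\pm c_\pm r^{-g_\pm}(\phi_1+o(1))\quad\text{as }r\to\infty,\qquad c_\pm>0,\quad g_\pm\in\{\gamma,\gamma'\}.$$

In the thin layer between the two free boundaries, the larger function is monotone in the normal direction. So $|U_{\pm1}-U|\le Cr^{-g_\pm}$ there too. Applying Lemma 2.1 on dyadic annuli and patching, we obtain defining functions with
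$$\begin{aligned}\tilde U_{\pm1}-\tilde U&=O^*(r^{-g_\pm})&&\text{for }r\ge1,\\ \tilde U_{\pm1}-\tilde U&=\pm c_\pm r^{-g_\pm}(\phi_1+o(1))&&\text{within distance }o(r)\text{ of }\Omega .\end{aligned}\tag{2.1}$$
The second line may be differentiated. We arrange that $\tilde U_{-1}=-r$ for $0<r\le\frac12$, and define $\tilde U_t$ by scaling.

**Lemma 2.2.** *There is a smooth $\psi>0$ on $\mathbb R^n\setminus\{0\}$, homogeneous of degree $-\beta$, with the following property. For each $T$ there is $R$ such that, for $|t|\le T$ and $0<a\le1$, the functions $\Phi_\pm=\tilde U_t\pm a\psi$ satisfy, in $\{r\ge R\}$,*
$$\pm\Delta\Phi_\pm<0\ \text{ on }\{\Phi_\pm\ge0\},\qquad \pm(1-|\nabla\Phi_\pm|)\ge c\,a\,r^{-\beta-1}\ \text{ on }\{\Phi_\pm=0\}.$$

*Proof.* As in [DJS], take $\psi=r^{-\beta}(\phi_1-c_1\tilde U/r)$ with $c_1>0$ small. In $\Omega$ we have $\Delta(r^{-\beta}\phi_1)=-(\beta^2+\lambda_1)r^{-\beta-2}\phi_1$. Hence $\Delta\psi\le-cr^{-\beta-2}$ on a conical neighbourhood of $\overline\Omega\setminus\{0\}$. Also $\mathcal B_U\psi=-c_1r^{-\beta-1}$.

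The set $\{\Phi_\pm\ge0\}$ lies within $Car^{-\beta}$ of $\Omega_t$, so $\Delta\tilde U_t=O(a^2r^{-2\beta-3})$ on it by Taylor's theorem. On $\{\Phi_\pm=0\}$, Taylor's theorem and (2.1) give $|\nabla\Phi_\pm|=1\mp(c_1+o(1))ar^{-\beta-1}$. ∎

Call $U$ **strict** if $\lambda_1>-\beta^2$ and $g_+=g_-=\gamma$. Our proof of Theorem A works for every strict cone. Theorem B also uses the following condition.

**(R)** No $a_i$ is a negative integer. The fields $r^{a_i}\phi_i$ with $a_i=0$ come from translations of $U$, and those with $a_i=1$ come from rotations.

**Proposition 2.3.** *The De Silva–Jerison cone in $\mathbb R^7$ is strict and satisfies (R).*

*Proof.* **The spectrum** (compare [ESV1, ERZ]). Put $p=x_7/r=\sin\vartheta$. Then $U=c\,rf(p)$ on $\{|p|<p_0\}$, where $p_0$ is the first zero of
$$f(p)={}_2F_1(-\tfrac12,3;\tfrac12;p^2)=1-3p^2-2p^4-\cdots.$$
All coefficients after the first are negative, so $p_0^2<\frac13$. At $\vartheta=\vartheta_0=\arcsin p_0$ we have $\mathcal B_U=-\partial_\vartheta+5\tan\vartheta_0$.

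The function $g=(1+p^2)/(1-p^2)^2$ satisfies
$$\Delta_\Sigma g=6g,\qquad \frac{g_\vartheta}g=\Big(4+2\,\frac{1-p^2}{1+p^2}\Big)\tan\vartheta .$$
Since $p_0^2<\frac13$, we get $\mathcal B_Ug<0$. Green's identity with $\phi_1$ gives $\lambda_1>-6>-\beta^2$.

Now separate variables. Let $\Lambda(k,j)$ be the eigenvalue belonging to a spherical harmonic of degree $k$ on $\mathbb S^5$ times a function of $\vartheta$ with $j$ zeros. The potential in the resulting ODE is $k(k+4)/\cos^2\vartheta$, so $\Lambda(k,j)-k(k+4)$ is nondecreasing in $k$.

* If $j\ge2$, then $\Lambda(k,j)$ is a Dirichlet eigenvalue of a smaller band. It therefore exceeds $6$, the first Dirichlet eigenvalue of $\Sigma$.
* Translations give $\Lambda(0,1)=0$ and, since $f-pf'>0$, also $\Lambda(1,0)=0$.
* Rotations give $\Lambda(1,1)=6$.
* Consequently $\Lambda(k,j)\ge7$ for $k\ge2$, and $\lambda_1=\Lambda(0,0)\le-5$.

As $a_i(a_i+5)=\lambda_i$, we conclude that $1<\gamma<2$ and that (R) holds.

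**The rates.** De Silva and Jerison [DJ] prove minimality by constructing a strict subsolution and a strict supersolution. These are continuous functions $0\le\underline W\le U\le\overline W$ on $\mathbb R^7$ such that:

* $\overline W(0)>0$, and $\overline W$ is superharmonic where positive, with slope less than $1$ on its free boundary;
* $\underline W\not\equiv0$ vanishes near $0$ and is subharmonic, with slope greater than $1$ on its free boundary.

Suppose $g_+=\gamma'$. Let $t\ge0$ be the largest number with $U_t\le\overline W$. The strong maximum principle and the slope condition give $U_t\prec\overline W$. Take $R$ from Lemma 2.2 with $T=t+1$, and choose $t_1\in(t,t+1)$ with $U_{t_1}\prec\overline W$ on $\overline{B_R}$.

Fix $a\in(0,1]$ and consider the strict subsolutions $\tilde U_s-a\psi$ on $\{r\ge R\}$, as $s$ increases from $t$ to $t_1$. They start below $\overline W$. Since $\gamma'>\beta$, they all lie below $\tilde U_t$ near infinity. They cannot touch $\overline W$ on $\{r=R\}$ by the choice of $t_1$, nor elsewhere because $\overline W$ is a supersolution. So $\tilde U_{t_1}-a\psi\le\overline W$ on $\{r\ge R\}$.

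Letting $a\to0$ gives $U_{t_1}\le\overline W$ everywhere, contradicting the choice of $t$. Hence $g_+=\gamma$.

For $g_-$, take the least $t\le0$ with $\underline W\le U_t$, and slide $\tilde U_s+a\psi$ downwards in the same way. ∎

From now on $U$ is a strict cone.

## 3. Rigidity and stability

**Lemma 3.1.** *Let $t\le0$.*

(a) *If $v$ is an entire minimizer of $J_1$ in $\mathbb R^d$ with $|v-U_t|\le Cr^{-\beta}$, then $v=U_t$.*

(b) *If $w$ is a Jacobi field of $U_t$ on $\mathbb R^d\setminus\{r=0\}$ with $|w|\le Cr^{-\beta}$, then $w=0$.*

*Proof.* (a) By nondegeneracy, a point of $\overline{\{v>0\}}$ with $r$ large lies within $Cr^{-\beta}$ of $\{U_t>0\}$. By (2.1), distinct leaves are separated by a multiple of $r^{-\gamma}$, and $\gamma<\beta$. So for $s'<t<s$ we have $U_{s'}\le v\le U_s$ outside a tube $\{r\le R(s,s')\}$. On each tube $v$ is bounded, by the mean value inequality. Hence $v\le U_s$ everywhere for large $s$.

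Let $s^*\ge t$ be the least such $s$, and suppose $s^*>t$. There are $s_k\uparrow s^*$ and points $(x_k,y_k)$ at which $v>U_{s_k}$. The $x_k$ are bounded. Translate by $y_k$ and pass to a limit. We get an entire minimizer $v_\infty\le U_{s^*}$, with equality at a point of $\overline{\{v_\infty>0\}}$. By (M3), $v_\infty=U_{s^*}$, which contradicts $|v_\infty-U_t|\le Cr^{-\beta}$.

Thus $v\le U_t$. Sliding up from $s=-\infty$ gives $v\ge U_t$.

(b) By scaling, assume $t\in\{0,-1\}$. For $t=0$ put $Z=(r^{-\gamma}+r^{-\gamma'})\phi_1$. For $t=-1$ put
$$Z=x\cdot\nabla U_{-1}-U_{-1}.\tag{3.1}$$
This Jacobi field is nonnegative because the leaves are ordered. By (2.1), the strong maximum principle and Hopf's lemma, it is comparable to $r^{-\gamma}$ on $\overline{\Omega_{-1}}\subset\{r\ge1\}$.

In both cases $w/Z\to0$, uniformly in $y$, as $|\log r|\to\infty$. Suppose $s=\sup w/Z>0$. After translating in $y$ and passing to a limit, the supremum is attained. The strong maximum principle or Hopf's lemma then gives $w=sZ$, contradicting the decay. The same applies to $-w$. ∎

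Below, "$u_k\to U_{-\infty}$" means that $u_k$ vanishes on each compact set for large $k$. For finite $t$, "$u_k\to U_t$" means $\tilde u_k\to\tilde U_t$ in $C^\infty_{\rm loc}$ off the axis.

**Proposition 3.2.** *Let $v_k$ minimize $J_{Q_k}$ in open sets $D_k$ exhausting $\mathbb R^d$. Let $u_k\le Cr$ be classical solutions off the axis with weights $P_k$, and let $M_k>0$. Assume that:*

* *$u_k\to U_t$ for some $t\in[-\infty,0]$;*
* *$Q_k\to1$ locally uniformly;*
* *$Q_k\to1$ and $(P_k-Q_k)/M_k\to0$ in $C^\infty_{\rm loc}$ off the axis.*

*If $|v_k-u_k|\le M_kr^{-\beta}$ in $D_k$, then $(v_k-u_k)/M_k\to0$ locally uniformly off the axis.*

*Proof.* It suffices to argue along subsequences, so let $M_k\to M\in[0,\infty]$.

If $M=\infty$ or $t=-\infty$, then $u_k/M_k\to0$ locally uniformly. The mean value inequality on balls of radius $R$ gives $\limsup v_k/M_k\le CR^{-\beta}$, locally uniformly. Let $R\to\infty$.

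Otherwise the $v_k$ are locally bounded, and they converge to $U_t$ by (M2) and Lemma 3.1(a). This settles the case $M>0$. If $M=0$, Lemma 2.1 produces a Jacobi field bounded by $r^{-\beta}$, which vanishes by Lemma 3.1(b). ∎

**Lemma 3.3.** *There is $\eta_0>0$ such that, if $Q$ is smooth and $|Q-1|\le\eta_0(1+r)^{-\beta-1}$, then $J_Q$ has an entire minimizer $v$ with $|v-U|\le C(1+r)^{-\beta}$.*

*Proof.* Let $\Phi_\pm=\tilde U\pm\psi$, and take $R_1$ so large that Lemma 2.2 applies for $r\ge R_1$. Fix $t>0$ so small that $|\tilde U_{\pm t}-\tilde U|<\psi$ on $\{r=R_1\}$. Since $\gamma<\beta$, there is $R_2>R_1$ such that $\pm(\tilde U_{\pm t}-\Phi_\pm)>0$ at every point of $\{r=R_2\}$ where either function is nonnegative.

For small $a>0$, these inequalities persist when $\tilde U_{\pm t}$ is replaced by
$$\Psi_\pm=(1\mp a)\tilde U_{\pm t}-a^2(4R_2^2\pm r^2).$$
In $\{r\le R_2\}$ we have $\pm\Delta\Psi_\pm<0$ on $\{\Psi_\pm\ge0\}$, and $|\nabla\Psi_\pm|=1\mp a+O(a^2)$ on $\{\Psi_\pm=0\}$.

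Let $W_+$ be the positive part of $\Psi_+$ for $r\le R_1$, of $\min(\Psi_+,\Phi_+)$ for $R_1\le r\le R_2$, and of $\Phi_+$ for $r\ge R_2$. Define $W_-$ likewise, using the maximum. These functions are continuous, $W_-\prec U\prec W_+$ for small $a$, and $|W_\pm-U|\le C(1+r)^{-\beta}$.

On its zero set, each piece has slope differing from $1$ by at least $2\eta_0(1+r)^{-\beta-1}$, for some $\eta_0>0$. So the pieces of every dilate $sW_\pm(\cdot/s)$ with $s\ge1$ are strict super- or subsolutions for $Q$.

Let $v_R$ minimize $J_Q$ in $B_R$ with boundary values $U$. For large $s$,
$$sW_-(\cdot/s)\le v_R\le sW_+(\cdot/s).$$
Decrease $s$ to $1$. Interior contact is excluded by (M4). Since $W_-\prec U\prec W_+$, contact on $\partial B_R$ could only be with the upper barrier, at a point near which $U$ vanishes. We excluded this too. So $W_-\le v_R\le W_+$. Let $R\to\infty$ and use (M2). ∎

## 4. Two linear lemmas

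Put $V=U_{-1}$. Let $S^\mu$ be the Fréchet space of smooth functions on $\mathbb R^n$ that are $O^*(r^\mu)$ and vanish for $r\le\frac12$. Seeley's extension operator, applied on dyadic annuli, extends functions with such bounds from $\overline\Omega$ or $\overline{\Omega_{-1}}$, linearly and continuously.

We have
$$|\tilde V|/r+|\nabla\tilde V|\ge c>0.\tag{4.1}$$
Therefore division by $\tilde V$ maps $\{f\in S^\mu:f=0\text{ on }F(V)\}$ continuously to $S^{\mu-1}$.

**Lemma 4.1.** *If $\mu>0$ is not a root, there is a continuous linear map $S^{\mu-2}\times S^{\mu-1}\to S^\mu$, $(f,g)\mapsto w$, such that $\Delta w=f$ in $\Omega_{-1}$ and $\mathcal B_Vw=g$ on $F(V)$.*

*Proof.* First we solve the same problem on the cone, for any real $\mu$ that is not a root. Subtracting $\tilde Ug$, we may assume $g=0$. With $s=\log r$, the coefficients of $w$ in the basis $\phi_i$ must satisfy
$$(\partial_s-a_i)(\partial_s+n-2+a_i)w_i=e^{2s}f_i .$$
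Invert each factor by integrating from $-\infty$ if its root is below $\mu$, and from $+\infty$ otherwise. The roots stay a positive distance from $\mu$, so $\|w(r\,\cdot)\|_{L^2(\Sigma)}\le Cr^\mu$. Elliptic estimates give $w=O^*(r^\mu)$. Extend $w$ and cut it off inside $B_1$.

By (2.1), this $w$ solves the problem on $\Omega_{-1}$ up to errors of the same type, with $\mu$ replaced by $\mu-1-\gamma$. Repeat finitely many times, raising the exponent slightly when necessary to avoid roots. Then subtract $\tilde Vg$. This reduces us to $g=0$ and $f\in S^{-n-2}$.

Write $w=Zh$, with $Z$ as in (3.1). The problem becomes $\operatorname{div}(Z^2\nabla h)=Zf$ with $\partial_\nu h=0$. The domain $\Omega_{-1}$ is a union of outward half-lines, $Z$ is comparable to $r^{-\gamma}$, and $n-1-2\gamma>1$. So the one-dimensional Hardy inequality gives
$$\int Z^2h^2r^{-2}\le C\int Z^2|\nabla h|^2\qquad\text{for }h\in C_c^\infty(\overline{\Omega_{-1}}).$$
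The Lax–Milgram theorem yields a solution with $\|w/r\|_{L^2}\le C\|rf\|_{L^2}$. Elliptic estimates give $w=O^*(r^{-\beta})$. Every step is linear and continuous. ∎

The next lemma is a Borel–Ritt theorem for the Laplacian along the axis. Let $\mathcal F$ be the space of smooth functions on $\mathbb R^d$ that have bounded derivatives of all orders, are supported in $\{r\le1\}$, and vanish to infinite order on the axis.

**Lemma 4.2.** *Let $\Gamma\subsetneq\mathbb R^n$ be a closed cone with nonempty interior. For every $m$ there are $m'$ and $C$ with the following property. For each $f\in\mathcal F$ there is $h\in C^\infty(\mathbb R^d)$, vanishing to infinite order on the axis, with*
$$\Delta h=f\ \text{ outside }\Gamma\times\mathbb R^\ell,\qquad|D^kh|\le C\|f\|_{C^{m'}}(1+r)^{2-n-k}\quad(k\le m).$$

*Proof.* Let $\mathcal N$ be the Newtonian potential of $\mathbb R^d$, normalized by $\Delta\mathcal NF=F$. Integrating its kernel in $y$ gives the kernel of $\mathbb R^n$. So for $F\in\mathcal F$,
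$$|D^k\mathcal NF|\le C_k\|F\|_{C^k}(1+r)^{2-n-k}.$$
Since $F$ vanishes to infinite order on the axis, the lowest-order term of the Taylor expansion of $\mathcal NF$ in $x$ is harmonic in $x$.

**Claim.** Let $a(x,y)$ be a homogeneous harmonic polynomial of degree $N$ in $x$, whose coefficients are functions of $y$ bounded together with all their derivatives. Let $0<\rho\le1$. Then there is $g\in\mathcal F$, supported in $\Gamma\times\mathbb R^\ell$, with
$$\mathcal Ng=a+O(r^{N+1}),\qquad\|g\|_{C^k}\le C_{N,k}\,\rho^{N-2-k}\|a\|_{C^{k+3}}\quad\text{for all }k.\tag{4.2}$$
Here norms of $a$ mean norms of its coefficients.

To prove the claim, let $\mathcal H$ be the space of harmonic polynomials in $x$ of degree at most $N$. For a smooth $w$, let $\Pi w(y)\in\mathcal H$ be the degree-$N$ Taylor polynomial of $w(\cdot,y)$ at $0$, projected to $\mathcal H$ along the multiples of $|x|^2$. By the remark on lowest-order terms, the first part of (4.2) follows once $\Pi\mathcal Ng=a$.

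For sources $g\in C_c^\infty(\operatorname{int}\Gamma\cap B_1)$ independent of $y$, the map $g\mapsto\Pi\mathcal Ng$ is onto $\mathcal H$. Otherwise some nonzero $p\in\mathcal H$ would satisfy $p(D)|x|^{2-n}=0$ on an open set. This is impossible, because each homogeneous part satisfies $p_j(D)|x|^{2-n}=c_j\,p_j(x)|x|^{2-n-2j}$ with $c_j\ne0$. Fix a linear right inverse $p\mapsto g_p$.

For bounded $b:\mathbb R^\ell\to\mathcal H$, the source $g(x,y)=g_{b(y)}(x)$ gives $\Pi\mathcal Ng=G*b$. The matrix kernel $G$ satisfies $\int G=\mathrm{Id}$ and $|G(y)|\le C(1+|y|)^{2-d}$. Its first moment is finite since $n>3$, so
$$\|G*b-b\|_\infty\le C\|\nabla b\|_\infty .$$
By Bernstein's inequality, if $\lambda=\lambda(N)$ is small, then $b\mapsto G*b$ is invertible on the Banach space of bounded functions with Fourier support in $\overline{B_\lambda}$. Now rescale. If $a$ has Fourier support in $\overline{B_{\lambda/\rho}}$, we obtain $g$ with $\Pi\mathcal Ng=a$ and $\|g\|_{C^k}\le C\rho^{N-2-k}\|a\|_\infty$.

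A general $a$ has a Littlewood–Paley decomposition $\sum_{i\ge0}a^{(i)}$, where $a^{(i)}$ has Fourier support in $\overline{B_{2^i\lambda/\rho}}$ and $\|a^{(i)}\|_\infty\le C2^{-i(k+3)}\|a\|_{C^{k+3}}$. The corresponding sources sum in every $C^k$, with the bound (4.2). The sum vanishes outside $\Gamma\times\mathbb R^\ell$, hence to infinite order on the axis. This proves the claim.

Put $F_0=f$. Given $F_N\in\mathcal F$ with $\mathcal NF_N=O(r^N)$, apply the claim to the degree-$N$ term of $\mathcal NF_N$ to get $g_N$, and put $F_{N+1}=F_N-g_N$. For $N\le m+2$ take $\rho=1$. For larger $N$ take $\rho$ so small that $\|g_N\|_{C^{N-3}}\le2^{-N}\|f\|_{C^0}$.

Then $F_N$ converges in every $C^k$ to some $F$ with $\|F\|_{C^m}\le C\|f\|_{C^{m'}}$. Take $h=\mathcal NF$. ∎

## 5. Proof of Theorem A

The construction depends on a small parameter $\tau>0$. All constants are independent of $\tau$, and $o(1)$ refers to $\tau\to0$.

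### Step 1. The neck size

Let $d_K$ be a regularized distance to $K$ [St, Ch. VI]. On $\mathbb R^\ell\setminus K$ define
$$\frac1\delta=\frac1\tau+\frac1{d_K},\qquad\varepsilon=\exp(-1/\delta),$$
and put $\delta=\varepsilon=0$ on $K$. If $K=\emptyset$, take $\delta=\tau$. Then $\delta$ is Lipschitz, $\delta\le\min(\tau,C\operatorname{dist}(\cdot,K))$, and off $K$
$$|D^k\delta|\le C_k\delta^{1-k},\qquad|D^k\varepsilon|\le C_k\,\varepsilon\,\delta^{-2k}.\tag{5.1}$$

Fix $\sigma\in(0,1)$ such that no number $1-\sigma+2j$ with $j\in\mathbb N$ is a root. On $X=\{r>0,\ y\notin K\}$ put
$$e=\min\{1,(\varepsilon/r)^\sigma\},\qquad\kappa=r/\delta^2 .$$
Write $f=\mathcal O(m)$ if $|\partial_x^p\partial_y^qf|\le C_{pq}\,m\,r^{-|p|}\delta^{-2|q|}$ for all $p,q$. By (5.1), it makes no difference in this definition whether $y$-derivatives are taken at fixed $x$ or at fixed $\xi=x/\varepsilon(y)$.

### Step 2. A formal solution

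We encode the free boundary condition as the identity $|\nabla\tilde u|^2=1+b\tilde u$, with an auxiliary unknown $b$. Put
$$b_U=\frac{|\nabla\tilde U|^2-1}{\tilde U},\qquad b_V=\frac{|\nabla\tilde V|^2-1}{\tilde V}.$$
Both are $O^*(1/r)$, and $b_V=-2H$ on $F(V)$. Let
$$w_0=\varepsilon\tilde V(x/\varepsilon),\qquad b_0=\varepsilon^{-1}b_V(x/\varepsilon),\qquad P=\{w_0\ge0\}\subset X .$$
Then $w_0-\tilde U=\mathcal O(re)$ and $b_0=\mathcal O(1/r)$. Also $w_0=-r$ for $r\le\varepsilon/2$.

For $j\ge1$ we construct
$$w_j=\mathcal O(re\kappa^{2j}),\qquad b_j=\mathcal O(r^{-1}e\kappa^{2j}),\tag{5.2}$$
vanishing for $r\le\varepsilon/2$, such that
$$\Delta_xw_j=-\Delta_yw_{j-1}\quad\text{on }P,\tag{5.3}$$
$$2\nabla_xw_0\cdot\nabla_xw_j-b_0w_j+g_j=b_jw_0\quad\text{on }X,\tag{5.4}$$
where
$$g_j=\sum_{i=1}^{j-1}\big(\nabla_xw_i\cdot\nabla_xw_{j-i}-b_iw_{j-i}\big)+\sum_{i=0}^{j-1}\nabla_yw_i\cdot\nabla_yw_{j-1-i}.$$

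Suppose the earlier terms are known. Then $\nabla_yw_i=\mathcal O(e\kappa^{2i+1})$ for $0\le i<j$. Hence
$$g_j=\mathcal O(e\kappa^{2j}),\qquad\Delta_yw_{j-1}=\mathcal O(r^{-1}e\kappa^{2j}),$$
and both vanish for $r\le\varepsilon/2$.

Write $w_j=\varepsilon W(\xi,y)$. Equation (5.3) and the restriction of (5.4) to $\{w_0=0\}$ become
$$\Delta_\xi W=-\varepsilon\Delta_yw_{j-1}\ \text{ in }\Omega_{-1},\qquad\mathcal B_VW=-\tfrac12g_j\ \text{ on }F(V).$$
Put $\mu=1-\sigma+2j$. The $\partial_y^q$ derivatives of these data, at fixed $\xi$, have size $(\varepsilon/\delta^2)^{2j}\delta^{-2|q|}$ in $S^{\mu-2}\times S^{\mu-1}$. The operator of Lemma 4.1 is linear, continuous and independent of $y$, so it commutes with $\partial_y$. It therefore gives $w_j$ satisfying (5.2).

The left side of (5.4) now vanishes on $\{w_0=0\}$. Dividing it by $w_0$ gives $b_j$, which also satisfies (5.2).

Let $w^N=\sum_{j=0}^Nw_j$ and $b^N=\sum_{j=0}^Nb_j$. Summing (5.3) and (5.4) gives, where $\kappa\le1$,
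$$\Delta w^N=\mathcal O(r^{-1}\kappa^{2N+2})\ \text{ on }P,\qquad|\nabla w^N|^2-1-b^Nw^N=\mathcal O(\kappa^{2N+2}).\tag{5.5}$$

### Step 3. Summation and cut-off

In the cusp $\mathcal C=\{0<r<5\delta^4\}$ we have $\kappa^2\le5r$ and $r\le\delta^2$. So $\mathcal O(m)$ implies $O^*(m)$ there. Call a function *flat* if it is $O^*(r^N)$ for every $N$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. In $\mathcal C$ we have $w_j=O^*(er^{j+1})$ and $b_j=O^*(er^{j-1})$. As in Borel's lemma, choose $\rho_j\downarrow0$, independent of $\tau$, so fast that
$$w=w_0+\sum_{j\ge1}\chi(r/\rho_j)w_j,\qquad b=b_0+\sum_{j\ge1}\chi(r/\rho_j)b_j$$
satisfy $w-w^N=O^*(er^{N+2})$ and $b-b^N=O^*(er^N)$ in $\mathcal C$, for all $N\ge0$. By (5.5), $|\nabla w|^2-1-bw$ is flat in $\mathcal C$, and $\Delta w$ is flat on $P\cap\mathcal C$.

Let $\zeta=\chi(r/\delta^4)$, extended by $0$ over $K$. It is smooth off the axis and is $O^*(1)$. Put
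$$\hat u=\zeta w+(1-\zeta)\tilde U,\qquad\hat b=\zeta b+(1-\zeta)b_U .$$
On $\mathcal C\cap\{r\ge\delta^4/2\}$ we have $e\le C_Nr^N$ for all $N$, so $w-\tilde U$ is flat there. Consequently
$$q:=|\nabla\hat u|^2-1-\hat b\hat u$$
is flat and supported in $\{r\le2\delta^4\}$.

Next, $\Delta\hat u$ is flat on $\mathcal C\cap\{\hat u\ge-2r^2\}$. For $r\ge\delta^4/2$ this holds because $\tilde U$ is harmonic near such points. For $r\le\delta^4/2$, such a point has $w_0\ge-Cr^2$, so by (4.1) it lies within $Cr^2$ of $P$. Since $\Delta w=O^*(1/r)$, Taylor expansion to order $N$ from $P$ bounds $|D^k\Delta w|$ by a flat term plus $Cr^{N-1-k}$. Here $N$ is arbitrary.

It follows that
$$f=\chi\big(r/(2\delta^4)\big)\,\chi(-\hat u/r^2)\,\Delta\hat u$$
is flat, because derivatives of the cut-offs cost only powers of $r$. Moreover
$$\Delta\hat u=f\quad\text{wherever }\hat u\ge-\min\{r^2,c_0r/2\}.\tag{5.6}$$
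Indeed, at such points both cut-offs equal $1$ if $r\le2\delta^4$, and both sides vanish otherwise.

The functions $f$ and $q$ are flat uniformly in $\tau$ and supported in $\{r\le4\tau^4\}$. So they extend to elements of $\mathcal F$ that tend to $0$ in every $C^k$ as $\tau\to0$.

### Step 4. An exact solution

Choose a closed cone $\Gamma$ with nonempty interior and $\Gamma\cap\overline\Omega=\{0\}$. On $\Gamma$ we have $\tilde U,\tilde V\le-cr$. So $\hat u\le-cr/2$ on $\Gamma\times\mathbb R^\ell$ for small $\tau$.

Apply Lemma 4.2 to $f$, letting the integer in that lemma tend to infinity sufficiently slowly as $\tau\to0$. With Taylor's theorem at the axis, we get $h$ such that
$$|D^kh|\le o(1)\min\{r^N,r^{2-n-k}\}\quad\text{for all }k,N.$$
Off the axis, define
$$\tilde u=\hat u-h,\qquad u=\tilde u^+,\qquad Q^2=|\nabla\tilde u|^2-\hat b\,\tilde u .$$
On the axis put $u=0$ and $Q=1$.

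We have
$$Q^2-1=q-2\nabla\hat u\cdot\nabla h+|\nabla h|^2+\hat bh,$$
with $\hat u=O^*(r)$ and $\hat b=O^*(1/r)$. So for small $\tau$, $Q$ is smooth and positive, $Q-1$ vanishes to infinite order on the axis, and
$$|D^k(Q-1)|\le o(1)\,(1+r)^{1-n-k}\quad\text{for all }k.\tag{5.7}$$

For small $\tau$, the set $\{\tilde u\ge0\}$ misses $\Gamma\times\mathbb R^\ell$ and lies in the region of (5.6). Thus $\Delta\tilde u=0$ on it. On $\{\tilde u=0\}$ we have $|\nabla\tilde u|=Q$ by definition. Hence $u$ is a classical solution with weight $Q$ off the axis.

If $y\notin K$ and $r<\varepsilon(y)/2$, then $\tilde u=-r-h<0$. So $u$ vanishes near $(0,y)$.

Finally, $|u-U|\le|h|+C\zeta\varepsilon^\sigma$. This vanishes to infinite order at each point of $\{0\}\times K$, so the blow-up there is $U$. Therefore
$$\operatorname{Sing}(u)=\{0\}\times K,\qquad|u-U|\le C(1+r)^{2-n}.$$

### Step 5. At every scale, $u$ is close to a leaf

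Let $\tau_k\to0$, $y_k\in\mathbb R^\ell$ and $r_k>0$. Put $u_k=r_k^{-1}u((0,y_k)+r_k\,\cdot)$, where $u$ is built with $\tau=\tau_k$. Pass to a subsequence with $-\varepsilon(y_k)/r_k\to t\in[-\infty,0]$. We claim that $u_k\to U_t$.

By construction,
$$\tilde u=\tilde U+\zeta(w_0-\tilde U)+o(1)\,O^*(r).$$
By (5.1), $\varepsilon(y')/\varepsilon(y)\to1$ uniformly when $|y'-y|\le C\delta(y)^4$.

If $t\ne0$, then $r_k\le C\varepsilon(y_k)\ll\delta(y_k)^4$. On rescaled compact sets we then have $\zeta=1$, and $\varepsilon(y_k+r_k\,\cdot)/\varepsilon(y_k)\to1$ smoothly. This gives the claim.

If $t=0$, consider points of a rescaled compact set off the axis at which $\zeta\neq0$. In the original variables they satisfy $|y-y_k|\le Cr_k\le Cr\le C\delta(y)^4$. So $\varepsilon(y)/r\to0$, and $e\to0$ there. Since $w_0-\tilde U=O^*(re)$ in $\mathcal C$, the claim follows again.

### Step 6. Minimality

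By (5.7) and Lemma 3.3, for small $\tau$ there is an entire minimizer $v$ of $J_Q$ with
$$S:=\sup r^\beta|v-u|<\infty .$$
Suppose $S=S_k>0$ along a sequence $\tau_k\to0$. Choose points $(x_k,y_k)$ at which $r^\beta|v-u|\ge S_k/2$. Rescale $u$ and $v$ about $(0,y_k)$ by $r_k=|x_k|$, and put $M_k=S_kr_k^{-\beta-1}$. Then
$$|v_k-u_k|\le M_kr^{-\beta},\qquad|v_k-u_k|(x_k/r_k,0)\ge M_k/2 .$$
The two rescalings have the same weight. By (5.7), it tends to $1$ uniformly, and smoothly off the axis. In view of Step 5, this contradicts Proposition 3.2.

Hence $u=v$ for all small $\tau$, so $u$ is an entire minimizer. By (5.7), $\|Q-1\|_{C^m}\le\eta$ for small $\tau$. ∎

## 6. Proof of Theorem B

We first show that the distance from a minimizer to $U$ cannot concentrate on the axis. Jacobi fields of $U$ are extended by zero outside $\overline{\{U>0\}}$.

**Lemma 6.1.** *Let $v_k$ minimize $J_{Q_k}$ in $B_1\subset\mathbb R^d$, and let $0<E_k\to0$. Suppose that $\|v_k-U\|_{L^2(B_1)}\le E_k$, and that $\|Q_k-1\|_{C^m(B_1)}=o(E_k)$ for all $m$. Then a subsequence of $(v_k-U)/E_k$ converges in $L^2(B_{2/3})$ to a Jacobi field $w$, defined off the axis, with $|w|\le Cr^{-\beta}$.*

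*Proof.* Put $\varrho=\frac34-|z|$. Let $S_k$ be the maximum of $\varrho^{d/2}r^\beta|v_k-U|$ on $\overline{B_{3/4}}$. It suffices to show that $S_k\le CE_k$. The conclusion then follows from Lemma 2.1 and dominated convergence, since $r^{-\beta}\in L^2_{\rm loc}$.

Suppose $S_k/E_k\to\infty$. We pass to subsequences freely. Let $z_k=(x_k,y_k)$ be a maximum point, and let $r_k$, $\varrho_k$, $m_k$ be the values there of $r$, $\varrho$, $|v_k-U|$. Then $m_k\ge S_k$ and
$$|v_k-U|\le2^{d/2}m_k(r_k/r)^\beta\quad\text{on }B_{\varrho_k/2}(z_k).$$
If $r_k/\varrho_k\to0$, rescaling by $r_k$ about $(0,y_k)$ contradicts Proposition 3.2. So $r_k\ge c\varrho_k$ for some $c\in(0,1)$.

Put $s_k=c\varrho_k/2$ and $f_k=(v_k-U)(z_k+s_k\,\cdot)/m_k$. These functions are uniformly bounded on $B_1$, and
$$|f_k(0)|=1,\qquad\|f_k\|_{L^2(B_1)}\le CE_k/S_k\to0 .$$
This is impossible in each of the following cases.

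* If $m_k/s_k$ is bounded below, the $f_k$ are equi-Lipschitz.
* If $m_k/s_k\to0$ and $\operatorname{dist}(z_k,F(U))\le Cs_k$, Lemma 2.1 gives a Jacobi field that vanishes almost everywhere but not at $0$.
* If $m_k/s_k\to0$ and $\operatorname{dist}(z_k,F(U))/s_k\to\infty$, then either $f_k$ is harmonic, or $f_k(0)=0$ by nondegeneracy. ∎

**Lemma 6.2** (compare [S1]). *Such a field has an expansion $w=\sum_\lambda w_\lambda$ in $B_{1/2}$, orthogonal on each sphere about $0$. Here $\lambda$ runs over the discrete set $\{a_i+k:i\ge1,\ k\in\mathbb N_0\}$, and $w_\lambda$ is a Jacobi field homogeneous of degree $\lambda$. Under (R), the fields of degree one in these expansions are exactly $Az\cdot\nabla U$ with $A\in\mathfrak{so}(d)$.*

*Proof.* Fix $i$. Put $h(r,y)=r^{-a_i}\int_\Sigma w(r\omega,y)\phi_i(\omega)\,d\omega$ and $b=n-1+2a_i>1$. Then
$$Lh:=h_{rr}+\tfrac br\,h_r+\Delta_yh=0,\qquad h=O^*(r^{-(b-1)/2}).$$

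On polynomials in $(r^2,y)$ of bounded degree, the map $p\mapsto L((1-r^2-|y|^2)p)$ is injective, by integration by parts with weight $r^b$. Hence it is bijective. So every such polynomial agrees on the unit half-sphere with a polynomial solution of $Lp=0$. The homogeneous polynomial solutions therefore give a complete orthogonal system of eigenfunctions in $L^2(r^b)$ of the half-sphere.

Consider the coefficient of $h(\rho\,\cdot)$ along an eigenfunction of degree $k$. It solves the usual Euler equation in $\rho$, because the boundary terms at $r=0$ are $O(r^{(b-1)/2})$. So it is a combination of $\rho^k$ and $\rho^{-k-(b+\ell-1)}$. The bound on $h$ excludes the second.

Thus $w$ expands in the fields $r^{a_i}\phi_i\,p(r^2,y)$, which have degree $a_i+k$. By (R), those of degree one are spanned by the rotations of $\mathbb R^n$ and the fields $y_j\partial_{x_i}U$. The latter are the rotations that mix $x$ and $y$. ∎

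Let $\mathcal U$ be the orbit of $U$ under rotations. It is a compact $C^1$ submanifold of $L^2(B_1)$, with tangent space $\{Az\cdot\nabla U\}$ at $U$. For $z$ near $z_0$ put
$$E(z,\rho)=\operatorname{dist}_{L^2(B_1)}(v_{z,\rho},\mathcal U)+\rho^{1/2}.$$

**Lemma 6.3.** *There are $\theta=\theta(d,U)\in(0,\frac12)$ and $\epsilon_0>0$ such that $E(z,\rho)\le\epsilon_0$ implies*
$$E(z,\theta\rho)\le\tfrac14\max\{E(z,\rho),E(z,\theta^2\rho)\}.$$

*Proof.* Fix $\theta$, and suppose the conclusion fails along a sequence with $E_k=E(z_k,\rho_k)\to0$. Rotate so that $U$ is a nearest point of $\mathcal U$. The rescaled weights are $1+O(\rho_k)$ in every $C^m$, and $\rho_k\le E_k^2$. So Lemma 6.1 gives a field $w$ with $\|w\|_{L^2(B_{1/2})}\le1$.

By Lemma 6.2, along a subsequence and for $s\le\frac12$,
$$\frac{E(z_k,s\rho_k)}{E_k}\to\mathcal E(s)=\Big(\sum_{\lambda\ne1}s^{2(\lambda-1)}\|w_\lambda\|^2_{L^2(B_1)}\Big)^{1/2}+cs^{1/2},\qquad0\le c\le1.$$
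Choose $\omega\in(0,\frac12]$ with $|\lambda-1|\ge\omega$ for all $\lambda\neq1$. Compare the terms with $\lambda>1$ to their values at $s=\frac12$, and those with $\lambda<1$ to their values at $s=\theta^2$. This gives
$$\mathcal E(\theta)\le C(d)\,\theta^\omega\max\{1,\mathcal E(\theta^2)\}.$$
The assumed failure gives $\mathcal E(\theta)\ge\frac14\max\{1,\mathcal E(\theta^2)\}$. These are incompatible if $C(d)\theta^\omega<\frac14$. ∎

**Excluding growth.** For $z\in F(v)$ near $z_0$, the Weiss energy
$$\mathcal W(z,\rho)=J_1(v_{z,\rho};B_1)-\int_{\partial B_1}v_{z,\rho}^2+C\rho$$
satisfies $\partial_\rho\mathcal W\ge\rho\int_{\partial B_1}|\partial_\rho v_{z,\rho}|^2$ for a suitable $C$ [W, EE, V]. So the density $\Theta(z)=\mathcal W(z,0^+)$ is upper semicontinuous. It takes a fixed value $\Theta_U$ on $\operatorname{Sing}_U(v)$. By the Cauchy–Schwarz inequality,
$$\|v_{z,\rho}-v_{z,\theta\rho}\|^2_{L^2(B_1)}\le C_\theta\big(\mathcal W(z,\rho)-\Theta(z)\big).\tag{6.1}$$

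Fix a small $\eta>0$. Choose $\rho_0$ with $E(z_0,\rho_0)<\epsilon_0$ and $\mathcal W(z_0,\rho_0)<\Theta_U+\eta$. Both inequalities persist on a closed ball $\overline B$ about $z_0$. The set
$$Y=\{z\in F(v)\cap\overline B:\Theta(z)\ge\Theta_U-\eta\}$$
is compact and contains $\operatorname{Sing}_U(v)\cap\overline B$.

For $z\in Y$ put $E_j=E(z,\theta^j\rho_0)$. If $\eta$ is small, (6.1) gives
$$E_{j+1}\le E_j+\epsilon_0\quad\text{for all }j.\tag{6.2}$$

We claim that $E_{j+1}\le E_j/4$ for all $j$. At a first index $j$ where this fails we have $E_j\le\epsilon_0$, so Lemma 6.3 gives $E_{j+2}\ge4E_{j+1}$. By (6.2), this forces $E_{j+1}\le\epsilon_0/3$. The argument then repeats at index $j+1$. Inductively, $E_{i+1}\ge4E_i$ and $0<E_i\le\epsilon_0/3$ for all $i>j$, which is absurd.

**Uniqueness.** Let $\alpha=\log4/\log(1/\theta)$. By homogeneity, the nearest points of $\mathcal U$ at the scales $\theta^j\rho_0$ and $\theta^{j+1}\rho_0$ differ by at most $CE_j$. So they converge to some $U_z\in\mathcal U$, and
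$$\|v_{z,\rho}-U_z\|_{L^2(B_1)}\le C\rho^\alpha\qquad(z\in Y,\ \rho\le\rho_0).\tag{6.3}$$
In particular $\operatorname{Sing}_U(v)\cap\overline B=Y$ is closed, and (1) holds.

**The manifold.** Let $L_z$ be the axis of $U_z$. For nearby $z,z'\in Y$, put $s=|z'-z|$ and $\xi=(z'-z)/s$. Using (6.3) at $(z,2s)$ and at $(z',s)$ gives
$$\|U_z(\cdot+\xi)-U_{z'}\|_{L^2(B_1)}\le Cs^\alpha.$$

Let $G$ be the group of rigid motions that preserve $U$. If $U\circ g=U$ on $B_1$, then $g$ preserves the axis, so $g\in G$ by homogeneity. Likewise, a Killing field that annihilates $U$ on $B_1$ annihilates it everywhere. Hence, for $g$ in any compact set of rigid motions,
$$\operatorname{dist}(g,G)\le C\|U\circ g-U\|_{L^2(B_1)}.$$
Since $G$ preserves the axis, it follows that
$$|L_z-L_{z'}|\le C|z-z'|^\alpha,\qquad\operatorname{dist}(z'-z,L_z)\le C|z-z'|^{1+\alpha}.$$
Near $z_0$, these inequalities say that $Y$ is a graph over a closed subset of $L_{z_0}$ satisfying the hypotheses of Whitney's $C^{1,\alpha}$ extension theorem [St, Ch. VI]. This proves (2). ∎
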